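\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{fact}[theorem]{Fact}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{cor}{Corollary}
\newtheorem{introtheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\PP}{\mathbb P}
\newcommand{\Aff}{\mathbb A}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\eps}{\varepsilon}

\title{Algebraic Polygons and Graphs of Extremal Girth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the bipartite algebraic graphs, over an algebraically closed field of any characteristic, whose edge set has the largest dimension permitted by their girth. Generically, every such graph is the incidence graph of the projective plane, the symplectic quadrangle or the split Cayley hexagon. We deduce the classification of algebraic generalized polygons in positive characteristic; in characteristic zero this is a theorem of Kramer and Tent. We also show that, in characteristic zero, there is only one three-dimensional algebraically defined graph of girth eight. The starting point is the purity argument from the proof of Zilber's restricted trichotomy.
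\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The purpose of this paper is to classify algebraic generalized polygons over algebraically closed fields of arbitrary characteristic. Kramer and Tent \cite{KT} did this in characteristic $0$, by passing to the complex numbers and using topology. As far as we know, the positive characteristic case has been open since then. We take a different route, suggested by the proof of Zilber's restricted trichotomy in \cite{Cas} and \cite{CHY}. It uses nothing about a polygon except its girth and its dimensions, and so it gives a statement that is new in every characteristic:

\begin{introtheorem}\label{T: main}
Let $K$ be an algebraically closed field, let $n\geq 3$, and let $\Gamma=(X_0,X_1,E)$ be an algebraic graph over $K$ of girth at least $2n$. Then
\[
\dim E\leq \frac{n}{2n-2}\,(\dim X_0+\dim X_1).
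\]
If equality holds, then $n\in\{3,4,6\}$, and $\Gamma$ is generically isomorphic to the classical $n$-gon over $K$.
\end{introtheorem}

Here is the meaning of the terms. An \textit{algebraic graph} consists of irreducible varieties $X_0,X_1$ and an irreducible locally closed set $E\subset X_0\times X_1$, which dominates each $X_i$ and has larger dimension than each. We regard it as a bipartite graph on $X_0(K)\sqcup X_1(K)$. The set of neighbors of a vertex is its \textit{panel}. A \textit{generic isomorphism} from $\Gamma$ to $(X_0',X_1',E')$ is a pair of constructible bijections, between dense open subsets of $X_i$ and of $X_i'$, that takes a dense open subset of $E$ onto a dense open subset of $E'$. So it is a birational equivalence, up to powers of Frobenius.

For $n=3,4,6$, the \textit{classical $n$-gon} is the graph $(G/P_0,G/P_1,G/B)$, where $G$ is $\mathrm{SL}_3$, $\mathrm{Sp}_4$ or $G_2$, and $P_0,P_1$ are the two maximal parabolic subgroups containing a Borel subgroup $B$, in either order. These are the projective plane, the symplectic quadrangle and the split Cayley hexagon. All three attain equality in Theorem \ref{T: main}, and we call any graph that does so \textit{extremal}.

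The inequality in Theorem \ref{T: main} is just the Moore bound; the content lies in the case of equality. Recall that the girth conjecture of Erd\H{o}s \cite{Erd} asks for graphs with $N$ vertices, about $N^{1+1/r}$ edges, and no cycles of length at most $2r$. The classical polygons over finite fields give such graphs for $r=2,3,5$ (see \cite{Ben}). Their girth persists over the algebraic closure, and among constructions with this property there is nothing else:

\begin{cor}
Let $r\geq 2$, let $X_0,X_1$ be constructible sets of dimension at most $d$, where $d\geq1$, and let $E\subset X_0\times X_1$ be a constructible bipartite graph without cycles of length at most $2r$. If $\dim E\geq(1+1/r)d$, then $r\in\{2,3,5\}$ and $d=r$.
\end{cor}

We stress that this says nothing about graphs whose girth is large only over particular finite fields.

Under a mild regularity assumption, the word `generically' can be removed from Theorem \ref{T: main}. Call an algebraic graph \textit{uniform} if $X_0$ and $X_1$ are smooth, and every vertex in $X_i$ has a non-empty panel of dimension $\dim E-\dim X_i$.

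\begin{introtheorem}\label{T: uniform}
Let $\Gamma$ be a uniform extremal graph. Then there are injective morphisms $\varphi_i:X_i\to G/P_i$, with open images, which embed $\Gamma$ as a subgraph of the classical $n$-gon.
\end{introtheorem}

We now return to polygons. A \textit{generalized $n$-gon} is a bipartite graph of diameter $n$ and girth $2n$ in which every vertex has at least three neighbors; see \cite{VM}. Finite ones exist only for $n\in\{2,3,4,6,8\}$, by Feit and Higman \cite{FH}, and Knarr \cite{Kn} proved a similar restriction for compact connected polygons of finite dimension. On the other hand, Tent \cite{Ten} constructed $n$-gons of finite Morley rank for every $n\geq 3$. The \textit{Moufang} polygons of finite Morley rank were classified by Kramer, Tent and Van Maldeghem \cite{KTV}. We assume no symmetry, and prove:

\begin{introtheorem}\label{T: polygons}
Let $\Gamma=(X_0,X_1,E)$ be a generalized $n$-gon with infinite panels, where $n\geq3$, and let $K$ be algebraically closed.
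\begin{enumerate}
\item Suppose $\Gamma$ is interpretable in $K$. Then $n\in\{3,4,6\}$. After removing subsets of smaller dimension from $X_0$, $X_1$ and $E$, one obtains an algebraic graph generically isomorphic to the classical $n$-gon.
\item Suppose $X_0$ and $X_1$ are smooth irreducible varieties over $K$, and $E$ is irreducible and locally closed in $X_0\times X_1$. Then $\Gamma$ is isomorphic, by a pair of bijective morphisms, to the classical $n$-gon over $K$.
\end{enumerate}
\end{introtheorem}

Part (2) is the classification of algebraic polygons (see Remark \ref{R: KT}). In part (1) one cannot expect an isomorphism: the slanted symplectic quadrangle of \cite{GJS}, obtained by Payne's derivation, is definable in $K$ and is not classical.

Our last application concerns the \textit{algebraically defined graphs} of Lazebnik and Woldar \cite{LW}. Given polynomials $f_2,\dots,f_r$, the graph $\Gamma_K(f_2,\dots,f_r)$ has two copies of $K^r$ as vertex sets, and $x$ is adjacent to $y$ if
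\[
x_j+y_j=f_j(x_1,y_1,\dots,x_{j-1},y_{j-1})\qquad (2\leq j\leq r).
\]
The graph $\Gamma_K(x_1y_1,x_1^2y_1)$ has girth eight. Its uniqueness over algebraically closed fields of characteristic $0$ was studied for $f_2,f_3\in K[x_1,y_1]$. Kronenthal and Lazebnik \cite{KL} proved it when $f_2=x_1y_1$, and with Williford \cite{KLW} when $f_2$ is a monomial. We settle the general case:

\begin{introtheorem}\label{T: ADG}
Let $K$ be algebraically closed, let $r\geq2$, and suppose that $\Gamma_K(f_2,\dots,f_r)$ has no cycles of length at most $2r$. Then $r\in\{2,3,5\}$, and the graph embeds in the classical $(r+1)$-gon. If $r=3$ and $K$ has characteristic $0$, the graph is isomorphic to $\Gamma_K(x_1y_1,x_1^2y_1)$.
\end{introtheorem}

\subsection{Strategy of proof}

Castle \cite{Cas}, and in all characteristics Castle, Hasson and Ye \cite[\S 6]{CHY}, show that a non-locally modular strongly minimal structure defined in an algebraically closed field has a one-dimensional universe. Their idea is that a curve meets itself in a degenerate way, and this produces a ramification point. By purity, ramification happens in codimension one. But the combinatorial structure detects ramification, so the codimension is also a multiple of the dimension of the universe.

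In Section \ref{S: purity} we apply this idea to graphs. The degenerate configurations are the walks that backtrack, and the girth assumption shows that the map sending a walk to its ends can be ramified nowhere else. Purity then forces the panels to be curves. A closer look at the resulting divisor shows that these curves are rational.

At this point we have only birational information, and the main difficulty is to find a complete model. In Section \ref{S: linear} we use the equation of the hypersurface of pairs at distance $n-2$ to map the vertices into projective spaces, so that panels become straight lines. The key statement, Proposition \ref{P: detection}, says that a degeneracy of this linear structure at individually generic vertices is always witnessed by a short walk. It plays the role that detection of closures plays in \cite{CHY}. In Section \ref{S: completion} we deduce that the closure of the graph is a generalized polygon.

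In Section \ref{S: identify}, a degree computation on the curve of geodesics between two opposite vertices gives the relation $d_0d_1=4\cos^2(\pi/n)$ for certain rational numbers $d_0,d_1$. Relations of this kind appear in the study of complex Fano manifolds with two $\PP^1$-bundle structures \cite{MOS}, \cite{Wat}, where a smooth projective model is given in advance. We then identify the polygon, directly for $n=3,4$, and by theorems of Ronan \cite{Ron} and of \cite{KTV} for $n=6$. Section \ref{S: proofs} contains the proofs of the theorems above.

\section{Preliminaries}

Throughout, $K$ is algebraically closed of characteristic exponent $p$. Thus in characteristic $0$ we have $p=1$, and every power of $p$ is $1$. Varieties are reduced, and are identified with their $K$-points. A constructible map agrees generically with a rational map followed by a negative power of Frobenius.

Our hypotheses are preserved by extension of $K$, and our conclusions descend by model completeness. So we assume that $K$ is uncountable, and we fix a countable algebraically closed subfield $k$ over which the data are defined. We write $\dim(a/b)$ for the transcendence degree of $k(a,b)$ over $k(b)$, and $\dim(a)$ for that of $k(a)$ over $k$. \textit{Generic} means generic over $k$, unless further parameters are named.

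\subsection{Graphs}

Indices of vertex sets are read modulo $2$, and we put $i^*=i+n$. Adjacency is written $\sim$. A \textit{walk} of length $r$ is a sequence $x_0\sim x_1\sim\dots\sim x_r$. It is a \textit{path} if it does not backtrack, that is, if $x_{j-1}\neq x_{j+1}$ for all $j$. In a graph of girth at least $2n$ we have:

\begin{itemize}
\item[(G1)] Two paths with the same ends, whose lengths add up to less than $2n$, are equal.
\item[(G2)] Let $1\leq r\leq n-2$. If two distinct neighbors of $m$ are each joined to $z$ by a path of length $r$, then $m$ is joined to $z$ by a path of length $r-1$.
\end{itemize}

For (G2), append $m$ to both paths. By (G1), one of the two resulting walks backtracks.

\subsection{Algebraic Geometry}

We use the following standard results. The first is Chevalley's criterion \cite[14.4.4]{EGA}, and the second follows from Zariski's main theorem.

\begin{fact}\label{F: AG}
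Let $f:W\to Y$ be a dominant morphism of irreducible varieties, with $Y$ normal.
\begin{enumerate}
\item If all non-empty fibers have dimension $\dim W-\dim Y$, then $f$ is universally open.
\item Suppose $f$ is injective on a dense open set. Then $K(W)/K(Y)$ is purely inseparable. If $f$ is finite, it is a universal homeomorphism. If $f$ is injective, then $f(W)$ is open and $W\to f(W)$ is finite.
\end{enumerate}
\end{fact}

\begin{fact}[{\cite[Proposition 3]{Abh}}]\label{F: Abh}
Let $R$ be a two-dimensional regular local ring with residue field $\kappa$. Let $v$ be a valuation of its fraction field which dominates $R$, and whose residue field is transcendental over $\kappa$. Then that residue field has the form $\kappa'(t)$, with $\kappa'$ finite over $\kappa$.
\end{fact}

The form of purity that we need is van der Waerden's. We include the proof, since we must allow inseparability and a singular source.

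\begin{lemma}\label{L: purity}
Let $f:W\to Y$ be a dominant morphism of irreducible varieties, injective on a dense open set, with $Y$ smooth. If $w$ is not isolated in its fiber, then $w$ lies on an irreducible divisor $Z\subset W$ with $\dim f(Z)<\dim Z$.
\end{lemma}
\begin{proof}
We may assume that $W$ is affine. There is a power $q$ of $p$ with $h^q\in K(Y)$ for every regular function $h$ on $W$. If all these $h^q$ were regular at $f(w)$, the fiber of $w$ would be a single point. So for some $h$ we have $h^q=r/s$, where $r,s$ are coprime in the factorial ring $\mathcal O_{Y,f(w)}$ and $s(f(w))=0$. After shrinking $Y$, the functions $r,s$ are regular, and their common zero set has codimension at least $2$. Let $Z$ be a component through $w$ of the zero set of $s\circ f$. Since $r\circ f=h^q\cdot(s\circ f)$, both $r$ and $s$ vanish on $f(Z)$.
\end{proof}

\section{Purity and the Dimension of the Panels}\label{S: purity}

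By generic flatness, every algebraic graph has a dense open subgraph that is uniform. So for Theorem \ref{T: main} there is no loss in the following.

\begin{assumption}
\textbf{Until the end of Section \ref{S: identify}, $\Gamma=(X_0,X_1,E)$ is a uniform algebraic graph of girth at least $2n$, where $n\geq3$.}
\end{assumption}

\subsection{The Moore Bound}

Put $a_i=\dim E-\dim X_i\geq1$. Every component of the panel of a vertex in $X_i$ has dimension $a_i$. Let $W_r^i$ be the variety of walks of length $r$ starting in $X_i$, and let $\eps:W^i_r\to X_i\times X_{i+r}$ send a walk to its ends.

\begin{lemma}\label{L: Moore}
The inequality of Theorem \ref{T: main} holds. If $\Gamma$ is extremal, then:
\begin{enumerate}
\item $\eps:W_{n-1}^i\to X_i\times X_{i+n-1}$ is dominant.
\item Each $W_r^i$ is irreducible, and so is the panel of a generic vertex.
\end{enumerate}
\end{lemma}
\begin{proof}
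The map $W^i_r\to W^i_{r-1}$ is a base change of a projection of $E$, so it is open by Fact \ref{F: AG}(1). By induction, $W^i_r$ has pure dimension $\dim X_i+a_i+\dots+a_{i+r-1}$, and the paths form a dense open subset of it. By (G1), $\eps$ is injective on paths of length $n-1$. Hence $\dim X_{i+n-1}\geq a_i+\dots+a_{i+n-2}$, that is,
\[
\dim E\geq a_i+\dots+a_{i+n-1}.
\]
Adding these inequalities for $i=0,1$ gives $2\dim E\geq n(a_0+a_1)$, which is the required bound.

In the extremal case both inequalities are equalities. So every component of $W^i_{n-1}$ dominates the irreducible variety $X_i\times X_{i+n-1}$. Since $\eps$ is injective on paths, there is only one component. Then $W_2^i=E\times_{X_{i+1}}E$ is irreducible too, which implies that the geometric generic fiber of $E\to X_{i+1}$ is irreducible. Openness now gives the irreducibility of all $W^i_r$, by induction on $r$.
\end{proof}

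\begin{assumption}
\textbf{Until the end of Section \ref{S: identify}, $\Gamma$ is extremal.}
\end{assumption}

\subsection{Panels are Rational Curves}

\begin{proposition}\label{P: curves}
We have $a_0=a_1=1$, so that $\dim X_i=n-1$. The panel of a generic vertex is a rational curve.
\end{proposition}
\begin{proof}
Put $W=W^i_{n-1}$ and $Y=X_i\times X_{i+n-1}$. For $1\leq j\leq n-2$, let $B_j\subset W$ be given by $x_{j-1}=x_{j+1}$. Forgetting $x_0$ identifies $B_1$ with $W^{i+1}_{n-2}$. So $B_1$ is irreducible of codimension $a_{i+1}$, and it contains a point $w$ lying on no other $B_j$.

In the walk $w$ we can move $x_1$ freely in the panel of $x_0=x_2$. So $w$ is not isolated in its $\eps$-fiber. Lemma \ref{L: purity} gives a divisor $Z\ni w$ that is contracted by $\eps$. As $\eps$ is injective on the open set of paths, $Z$ lies in some $B_j$, and $j=1$ by the choice of $w$. Thus $a_{i+1}=1$.

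Now $\eps(B_1)=\eps(W^i_{n-3})$ has codimension $2$ in $Y$. Let $R$ be the local ring of $Y$ at its generic point, with residue field $\kappa$. The field $K(W^i_{n-3})$ is purely inseparable over $\kappa$, and $K(B_1)$ is the function field over it of the panel of the generic vertex $x_2\in X_i$. Choose a valuation $v$ of $K(W)$ centered at $B_1$. Its residue field contains $K(B_1)$, and is purely inseparable over the residue field of $v|_{K(Y)}$. Apply Fact \ref{F: Abh} to $v|_{K(Y)}$. We find that $K(B_1)$ embeds in $\overline\kappa(t^{1/q})$ over $\kappa$, for some power $q$ of $p$. By L\"uroth's theorem, the panel is rational.
\end{proof}

\begin{corollary}\label{C: charts}
$\Gamma$ is generically isomorphic to a uniform extremal graph whose vertex sets are open subsets of $\Aff^{n-1}$.
\end{corollary}
\begin{proof}
Take a generic walk $x_0,\dots,x_{n-1}$. Let $F_0$ be the algebraic closure of $k(x_0)$, and $F_r$ the perfect closure of $F_0(x_1,\dots,x_r)$. The panel of $x_r$ is a curve of genus $0$ over the perfect field $F_r$, with generic point $x_{r+1}$. It has a smooth $F_r$-point: for $r=0$ this is clear, and for $r\geq1$ we can take $x_{r-1}$. So $F_{r+1}$ is the perfect closure of a simple transcendental extension of $F_r$.

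By (G1), $F_{n-1}$ is the perfect closure of $F_0(x_{n-1})$, and $x_{n-1}$ is generic over $F_0$. So there is a constructible bijection between dense open subsets of the vertex set containing $x_{n-1}$ and of $\Aff^{n-1}$. Do this for both vertex sets, transport $E$, enlarge $k$, and shrink to a uniform subgraph.
\end{proof}

\subsection{Generic Walks}

A walk $x_0,\dots,x_r$ is \textit{generic from $x_0$ over $b$} if each $x_{j+1}$ is a generic point of the panel of $x_j$ over $(b,x_0,\dots,x_j)$. The next lemma expresses in three ways that the graph is connected.

\begin{lemma}\label{L: connected}
\begin{enumerate}
\item If $x_0,\dots,x_r$ is generic from $x_0$ over $b$, and $r\geq n-1$, then $x_r$ is generic over $(b,x_0)$.
\item Let $f$ be a rational function on $X_i$, defined over $k(b)$. If $f$ is constant on the panel of a vertex of $X_{i+1}$ that is generic over $b$, then $f$ is constant.
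\item Let $m$ be a generic vertex with $\dim(m/b)=n-2$, and let $y$ be generic in the panel of $m$ over $(b,m)$. Then $y$ is generic over $b$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The path $x_0,\dots,x_{n-1}$ has dimension $n-1$ over $(b,x_0)$, and is determined by its ends. So $x_{n-1}$ is generic over $(b,x_0)$, and then so are the later vertices.

(2) Take a walk of length $2n$ starting in $X_i$ and generic over $b$. Then $f$ has the same value at its two ends, and these are independent generic points by (1).

(3) Suppose not. Since $\dim(m,y/b)=n-1$, the vertex $m$ is then generic in the panel of $y$ over $(b,y)$. This panel is irreducible. So if $m'$ is generic in it over $(b,m,y)$, then $m'$ is conjugate to $m$ over $b$. We can repeat the argument with $m'$ in place of $m$. This produces arbitrarily long walks, generic from $m$ over $b$, in which every second vertex has dimension $n-2$ over $b$. That contradicts (1).
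\end{proof}

\section{A Linear Representation}\label{S: linear}

\begin{assumption}
\textbf{Until the end of Section \ref{S: identify}, $X_0$ and $X_1$ are open subsets of $\Aff^{n-1}$.} This is allowed by Corollary \ref{C: charts}.
\end{assumption}

\subsection{The Pairing}

Let $D_i$ be the closure of $\eps(W^i_{n-2})$ in $\Aff^{n-1}\times\Aff^{n-1}$. It is irreducible of dimension $2n-3$, and it dominates both factors. Its generic points are exactly the pairs of ends of generic walks of length $n-2$. Let $\Delta_i(x,y)$ be an irreducible polynomial over $k$ defining $D_i$. Reversing walks shows that $\Delta_{i^*}(y,x)$ is a constant multiple of $\Delta_i(x,y)$.

Write $\Delta_i(x,y)=\sum_s f_s(x)g_s(y)$ with as few terms as possible, so that the $f_s$ are linearly independent, and so are the $g_s$. This gives finite-dimensional vector spaces $V_i$, polynomial maps $v_i:X_i\to V_i$ whose images span, and perfect pairings $V_i\times V_{i^*}\to K$, such that
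\[
\Delta_i(x,y)=\langle v_i(x),v_{i^*}(y)\rangle .
\]
For $n$ odd we take $V_1$ to be the dual of $V_0$. For $n$ even, each $V_i$ carries a non-degenerate form that is symmetric or skew-symmetric. In both cases orthogonality, written $\perp$, is a symmetric relation. For a generic vertex $x\in X_i$, we write $[x]\in\PP(V_i)$ for the class of $v_i(x)$.

\begin{lemma}\label{L: injective}
If $x,x'\in X_i$ are generic and $[x]=[x']$, then $x=x'$.
\end{lemma}
\begin{proof}
Let $x=x_0,\dots,x_{n-2}$ be generic from $x$ over $x'$. Then $\Delta_i(x',x_{n-2})=0$ and $\dim(x_{n-2}/x')\geq n-2$. So $(x',x_{n-2})$ is generic in $D_i$, and $x_{n-2}$ is joined to $x'$ by a path of length $n-2$.

Suppose that $x_r$ is joined to $x'$ by a path of length $r\geq1$. The same is true of all conjugates of $x_r$ over $(x',x_0,\dots,x_{r-1})$, and these are infinitely many neighbors of $x_{r-1}$. By (G2), $x_{r-1}$ is joined to $x'$ by a path of length $r-1$. Descending to $r=0$ gives $x=x'$.
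\end{proof}

\subsection{Panels are Lines}

\begin{proposition}\label{P: lines}
Let $m\in X_{i+1}$ be generic. Then the image under $v_i$ of the panel of $m$ spans a two-dimensional subspace $\ell(m)\subset V_i$.
\end{proposition}
\begin{proof}
Let $k'$ be the algebraic closure of $k(m)$, and let $t\mapsto y(t)$ be a birational parametrization of the panel over $k'$. We can write $\Delta_i(y(t),x)$ as an element of $k'(t)$ times a non-empty product of irreducible polynomials $\Psi\in k'[t,x]\setminus k'[t]$.

Let $(t,x)$ be a generic zero over $k'$ of one such $\Psi$, and put $y=y(t)$. Then $t\notin k'$, so $y$ is a generic neighbor of $m$, and $\dim(m,y,x)=2n-2$. On the other hand, $\dim(y,x)\leq 2n-3$ and $\dim(m/y,x)\leq1$. So both are equalities. Hence $y$ and $x$ are the ends of a generic walk of length $n-2$, and adding $m$ gives a generic walk of length $n-1$. It follows that $x$ is generic over $k'$, and that $y$ is the neighbor of $m$ on the unique path of length $n-1$ from $m$ to $x$.

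Thus, for $x$ generic over $k'$, each $\Psi(\cdot,x)$ has a root, and all these roots coincide. So there is only one $\Psi$ up to scalars, and it has a single root in $t$. Being irreducible over $k'(x)$, it has the form $\alpha(x)t^q+\beta(x)$, where $q$ is a power of $p$. The polynomials $\alpha,\beta$ are linearly independent, because $\Psi$ is irreducible and involves both $t$ and $x$. So
\[
\Delta_i(y(t),x)=c(t)\,\bigl(\alpha(x)t^q+\beta(x)\bigr)^\mu
\]
for some $\mu\geq 1$ and $c\in k'(t)$.

If a polynomial is irreducible over some field, then its factors over the algebraic closure all have the same multiplicity, and this is a power of $p$. For $t\notin k'$, this applies to $\Delta_i(y(t),\cdot)$ over $k(y(t))$, and to $\Psi(t,\cdot)$ over $k'(t)$. So $\mu$ is a power of $p$, and
\[
\Delta_i(y(t),x)=c(t)\,\bigl(\alpha(x)^\mu t^{q\mu}+\beta(x)^\mu\bigr).
\]
The map $v\mapsto\langle v,v_{i^*}(x)\rangle$ identifies $V_i$ with a space of polynomials in $x$. Under this identification, the vectors $v_i(y(t))$ span the plane generated by $\alpha^\mu$ and $\beta^\mu$.
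\end{proof}

\begin{lemma}\label{L: nondegenerate}
Let $A\subset V_i$ be any two-dimensional subspace, and let $u\in X_{i^*+1}$ be generic over a basis of $A$. Then the pairing $A\times\ell(u)\to K$ is non-degenerate.
\end{lemma}
\begin{proof}
Let $a,b$ be the basis. The vectors $v_{i^*}(x)$ span $V_{i^*}$, so $\langle a,v_{i^*}(x)\rangle/\langle b,v_{i^*}(x)\rangle$ is a non-constant rational function on $X_{i^*}$. By Lemma \ref{L: connected}(2), it is not constant on the panel of $u$. So $a$ and $b$ define linearly independent forms on $\ell(u)$.
\end{proof}

\subsection{Detecting Degeneracy}

The next statement is what allows us to complete the graph without creating short cycles.

\begin{proposition}\label{P: detection}
Let $m\in X_j$ and $u\in X_{j^*}$ each be generic, with $\dim(m,u)=2n-3$. Then the pairing $\ell(m)\times\ell(u)\to K$ is degenerate if and only if $(m,u)\in D_j$.
\end{proposition}
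\begin{proof}
Suppose $(m,u)\in D_j$. Then there is a generic walk $m,\dots,x,u$ of length $n-2$. Every neighbor of $m$ is joined to $x$ by a walk of length $n-2$. So $[x]$ is a point of $\PP(\ell(u))$ orthogonal to $\ell(m)$.

Conversely, suppose that $N=\ell(u)\cap\ell(m)^\perp$ is non-zero. Let $y$ be generic in the panel of $m$ over $(m,u)$. Since $\dim(m/u)=n-2$, Lemma \ref{L: connected}(3) shows that $y$ is generic over $u$. So there is a generic walk $y,\dots,x,u$ of length $n-1$. We have $[y]\perp[x]$. But $[y]$ is not orthogonal to all of $\ell(u)$, because $y$ and a generic neighbor of $u$ form a generic pair. Hence $[x]$ is the only point of $\PP(\ell(u))$ orthogonal to $[y]$, and therefore $[x]=\PP(N)$.

By Lemma \ref{L: injective}, it follows that $x$ depends only on $(m,u)$, and not on $y$. So infinitely many neighbors $y$ of $m$ are joined to this one vertex $x$ by paths of length $n-2$. By (G2), $m$ is joined to $x$ by a path of length $n-3$. Since $x\sim u$, we get $(m,u)\in D_j$.
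\end{proof}

\section{Completing the Graph}\label{S: completion}

\subsection{The Completion}

\begin{definition}
Let $\widehat X_j$ be the normalization of the $k$-locus of $([m],\ell(m))$ in $\PP(V_j)\times\operatorname{Gr}(2,V_{j+1})$, where $m\in X_j$ is generic. By Lemma \ref{L: injective}, we can identify the generic points of $X_j$ with those of $\widehat X_j$. Let $\widehat E\subset\widehat X_0\times\widehat X_1$ be the $k$-locus of a generic edge, and put $\widehat\Gamma=(\widehat X_0,\widehat X_1,\widehat E)$.
\end{definition}

So $\widehat X_j$ is a normal projective variety of dimension $n-1$, and $\widehat\Gamma$ is generically isomorphic to $\Gamma$. The maps $x\mapsto[x]$ and $x\mapsto\ell(x)$ are now morphisms on all of $\widehat X_j$. We view $\ell$ as a vector bundle of rank $2$. Let $H_j$ be the pullback of $\mathcal O(1)$ from $\PP(V_j)$, and let $\Lambda_j=(\det\ell)^{\vee}$. We write $x\perp y$ for $[x]\perp[y]$.

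\begin{proposition}\label{P: Plucker}
\begin{enumerate}
\item For all $m\in\widehat X_j$ and $u\in\widehat X_{j^*}$, we have $m\perp u$ if and only if the pairing $\ell(m)\times\ell(u)\to K$ is degenerate.
\item There is a rational number $d_j>0$ such that $\Lambda_j$ is numerically equivalent to $d_jH_j$.
\item $H_j$ is ample, so that $\widehat X_j\to\PP(V_j)$ is finite.
\end{enumerate}
\end{proposition}
\begin{proof}
On $\widehat X_j\times\widehat X_{j^*}$, the pairing of $[m]$ with $[u]$ is a section $\sigma$ of $H_j\boxtimes H_{j^*}$. The determinant of the pairing of $\ell(m)$ with $\ell(u)$ is a section $\delta$ of $\Lambda_j\boxtimes\Lambda_{j^*}$. Neither section vanishes on a whole fiber of either projection. For $\sigma$ this holds because the images of the vertex sets span, and for $\delta$ it is Lemma \ref{L: nondegenerate}.

So every component of either zero set is a divisor dominating both factors. Its generic point $(m,u)$ has generic coordinates, and $\dim(m,u)=2n-3$. By the definition of $\Delta_j$ and by Proposition \ref{P: detection}, both zero sets are therefore equal to the locus of a generic point of $D_j$. This proves (1). It also shows that $\operatorname{div}\delta=d_j\operatorname{div}\sigma$ for some rational $d_j>0$, and restricting to a fiber gives (2). Finally, $H_j\otimes\Lambda_j$ is ample by the construction of $\widehat X_j$, so (3) follows from (2).
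\end{proof}

\begin{proposition}\label{P: bundle}
\begin{enumerate}
\item For every vertex $m$ of $\widehat\Gamma$, the map $y\mapsto[y]$ is a bijection from the panel of $m$ onto the line $\PP(\ell(m))$.
\item The walks of length $r$ in $\widehat\Gamma$ starting in $\widehat X_i$ form an irreducible projective variety, whose generic points are the generic walks of $\Gamma$. Those starting at a given vertex also form an irreducible variety.
\item Any $x\in\widehat X_i$ and $y\in\widehat X_{i+n-1}$ are joined by a walk of length $n-1$.
\item If $x\in\widehat X_i$ and $y\in\widehat X_{i^*}$ are joined by a walk of length at most $n-2$, then $x\perp y$.
\end{enumerate}
\end{proposition}
\begin{proof}
The map $(m,y)\mapsto(m,[y])$ sends $\widehat E$ to the $\PP^1$-bundle $\PP(\ell)$ over $\widehat X_j$. It is finite by Proposition \ref{P: Plucker}(3), and it is dominant and generically injective. Its target is normal, so it is a universal homeomorphism by Fact \ref{F: AG}(2). This gives (1). It also shows that each space of walks is homeomorphic to a $\PP^1$-bundle over the previous one, which gives (2).

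For (3), the map sending a walk of length $n-1$ to its ends is proper and dominant. For (4), the walk has the same parity as $n$, so we can make its length exactly $n-2$ by backtracking. Orthogonality of the ends is a closed condition, and it holds for the generic walk of that length.
\end{proof}

\subsection{The Completion is a Polygon}

\begin{proposition}\label{P: polygon}
$\widehat\Gamma$ is a generalized $n$-gon. Vertices $x\in\widehat X_i$ and $y\in\widehat X_{i^*}$ are opposite (that is, at distance $n$) if and only if $x\not\perp y$.
\end{proposition}
\begin{proof}
Call a path of length $n$ \textit{good} if its ends are not orthogonal. We show that all paths of length $n$ are good.

Let $x_0,\dots,x_{n+2}$ be a path. By Proposition \ref{P: bundle}(1), $\ell(x_1)$ is spanned by $[x_0]$ and $[x_2]$, and $\ell(x_{n+1})$ is spanned by $[x_n]$ and $[x_{n+2}]$. Since $x_2\perp x_n$, the matrix of the pairing in these bases is triangular. So Proposition \ref{P: Plucker}(1) gives
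\[
x_1\not\perp x_{n+1}\quad\Longleftrightarrow\quad x_0\not\perp x_n\ \text{ and }\ x_2\not\perp x_{n+2}.
\]
Thus shifting a good path by one step, in either direction, gives a good path. Consequently, if one subpath of length $n$ of a long path is good, then all of them are.

Now take any path of length $n$, and extend it by $2n-1$ further steps, each generic over everything before it. By Proposition \ref{P: bundle}(2) and (3), the vertex reached after $n-1$ of these steps is generic. So the last $n$ steps form a generic walk. Its ends are independent generic vertices, so it is good. Hence the original path is good.

Suppose there is a cycle of length $2s<2n$. Going around it for $n$ steps gives a path whose ends are also joined by a walk of length $|2s-n|\leq n-2$. This path is not good, by Proposition \ref{P: bundle}(4), a contradiction. So the girth is at least $2n$. The diameter is at most $n$ by Proposition \ref{P: bundle}(3), and the panels are infinite. Hence $\widehat\Gamma$ is a generalized $n$-gon. The last assertion follows from Proposition \ref{P: bundle}(4) and the fact that all paths of length $n$ are good.
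\end{proof}

\section{Identifying the Polygon}\label{S: identify}

\subsection{The Restriction on $n$}

\begin{proposition}\label{P: Cartan}
We have $d_0d_1=4\cos^2(\pi/n)$. Consequently $n\in\{3,4,6\}$, and one of $d_0,d_1$ lies in $p^{\ZZ}$.
\end{proposition}
\begin{proof}
Fix opposite vertices $x_0\in\widehat X_0$ and $x_n$. The walks of length $n$ between them are all paths, and there is exactly one through each neighbor of $x_0$. So they form a projective variety of dimension $1$. Let $C$ be the normalization of an irreducible curve in this variety, and let $x_j:C\to\widehat X_j$ give the $j$th vertex. Put $e_j=\deg x_j^*H_j$. Then $e_0=e_n=0$. For $0<j<n$, the vertex $x_j$ determines the path by (G1), so $e_j>0$.

For $0<j<n$, the points $[x_{j-1}]$ and $[x_{j+1}]$ are distinct everywhere on $C$. So the bundle $x_j^*\ell$ is the direct sum of the two corresponding line bundles. Taking degrees gives
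\[
e_{j-1}+e_{j+1}=d_je_j .
\]
With $f_j=\sqrt{d_j}\,e_j$ and $c=\sqrt{d_0d_1}$, this reads $f_{j-1}+f_{j+1}=cf_j$. Multiply by $\sin(j\pi/n)$ and sum over $0<j<n$. As $\sum_jf_j\sin(j\pi/n)>0$, we get $c=2\cos(\pi/n)$. So $d_0d_1=2+2\cos(2\pi/n)$ is a rational algebraic integer strictly between $0$ and $4$. It is therefore $1$, $2$ or $3$, and $n$ is $3$, $4$ or $6$.

Next, consider a panel contained in $\widehat X_j$. It maps bijectively onto a line. So its normalization is $\PP^1$, the normalization map is bijective, and the degree of $H_j$ on it is a power of $p$. The degree of $\Lambda_j$ on it is an integer, so $d_j\in\ZZ[1/p]$. Since $d_0d_1$ is $1$ or a prime, one of the two factors is a unit of $\ZZ[1/p]$.
\end{proof}

\begin{assumption}
\textbf{Exchanging the two vertex sets if necessary, we assume that $d_0\in p^{\ZZ}$. We call the elements of $\widehat X_1$ points.}
\end{assumption}

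\subsection{Pencils are Flat}

\begin{proposition}\label{P: flat}
Let $y$ be a point.
\begin{enumerate}
\item The hyperplane $[y]^\perp\subset V_{1^*}$ is spanned by the $[z]$ with $z$ at distance $n-2$ from $y$.
\item There is a three-dimensional subspace $\Pi_y\subset V_1$ such that $x\mapsto\ell(x)$ is a bijection from the panel of $y$ onto the set of lines of $\PP(\Pi_y)$ through $[y]$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) Suppose $v\in V_1$ is orthogonal to all these $[z]$, and that $v$ and $[y]$ span a plane $A$. A vertex $u\in\widehat X_{1^*+1}$ generic over $(y,v)$ is at distance $n-1$ from $y$. So it has a neighbor $z$ at distance $n-2$ from $y$. Then $[z]\in\PP(\ell(u))$ is orthogonal to $A$, contradicting Lemma \ref{L: nondegenerate}.

(2) Let $t\mapsto x(t)$, for $t\in\PP^1$, be the normalization of the panel of $y$. The lines $N_t=\ell(x(t))/[y]$ in $V_1/[y]$ form a line bundle $N$, and $N^\vee$ is the pullback of $\Lambda_0$. So $N^\vee\cong\mathcal O(e)$, where the positive integer $e$ is a power of $p$, by our assumption on $d_0$.

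Each $z$ at distance $n-2$ from $y$ defines a section $s_z$ of $N^\vee$. It vanishes at $t$ exactly when no neighbor of $x(t)$ is opposite to $z$, that is, when $x(t)$ is at distance $n-3$ from $z$. This happens for exactly one $t$. So $s_z$ is the $e$th power of a linear form. Because $e$ is a power of $p$, the $e$th powers of linear forms make up a two-dimensional vector space. By (1), the morphism $t\mapsto N_t$ is given by sections in this space. It is not constant, so it is a bijection onto a line of $\PP(V_1/[y])$.
\end{proof}

Together with Proposition \ref{P: bundle}(1), this shows that $w\mapsto[w]$ is a bijection from the set of points at distance at most $2$ from $y$ onto the plane $\PP(\Pi_y)$.

\subsection{The Three Cases}

For hexagons we need three published results. Recall that a point $y$ of a generalized hexagon is \textit{distance-$2$-regular} if the following holds. For $z$ opposite to $y$, let $y^z$ be the set of points at distance $2$ from $y$ and at distance $4$ from $z$. Then any two of the sets $y^z$ that share two points are equal.

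\begin{fact}\label{F: hexagon}
\begin{enumerate}
\item (\cite{Ron}; see also \cite[\S 6.3]{VM}) A generalized hexagon all of whose points are distance-$2$-regular is Moufang.
\item (\cite[Theorem A]{KTV}) An infinite Moufang hexagon of finite Morley rank is, up to duality, the split Cayley hexagon over an algebraically closed field.
\item (\cite[Theorem 4.15]{Poi}) An infinite field interpretable in $K$ is definably isomorphic to $K$.
\end{enumerate}
\end{fact}

\begin{theorem}\label{T: classical}
There is a constructible isomorphism from $\widehat\Gamma$ to the classical $n$-gon over $K$.
\end{theorem}
\begin{proof}
Suppose $n=3$. Any two points are at distance at most $2$. So $w\mapsto[w]$ is a bijection from $\widehat X_1$ onto the plane $\PP(V_1)$. By Proposition \ref{P: flat}(2), the panels correspond to all the lines of this plane.

Suppose $n=4$. By Proposition \ref{P: flat}, $[y]^\perp=\Pi_y$ for each point $y$, so $\dim V_1=4$. The finite, generically injective map $\widehat X_1\to\PP(V_1)$ is then onto, and it is bijective by Fact \ref{F: AG}(2). Every point is orthogonal to itself, so the form on $V_1$ is symplectic. By Proposition \ref{P: flat}(2), the panels correspond to the totally isotropic lines. This is the symplectic quadrangle.

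Suppose $n=6$. For $z$ opposite to $y$, the set $y^z$ corresponds to the line $\PP(\Pi_y\cap[z]^\perp)$ of the plane $\PP(\Pi_y)$. So every point is distance-$2$-regular. Since $\widehat\Gamma$ is definable in $K$, it has finite Morley rank. By Fact \ref{F: hexagon}(1) and (2), it is up to duality the split Cayley hexagon over some field $F$. The usual coordinatization of this hexagon \cite[Chapter 3]{VM} defines in $\widehat\Gamma$, with parameters, a copy of $F$ and an isomorphism with the standard hexagon over that copy. By Fact \ref{F: hexagon}(3), the copy is definably isomorphic to $K$.
\end{proof}

\section{Proofs of the Main Theorems}\label{S: proofs}

We now drop all standing assumptions on $\Gamma$.

\subsection{The Generic Classification}

\begin{proof}[Proof of Theorem \ref{T: main}]
The inequality is Lemma \ref{L: Moore}. If equality holds, then $n\in\{3,4,6\}$ by Proposition \ref{P: Cartan}. Moreover, $\Gamma$ is generically isomorphic to $\widehat\Gamma$, which is classical by Theorem \ref{T: classical}.
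\end{proof}

\begin{proof}[Proof of the Corollary]
Let $E'\subset E$ be irreducible, locally closed and of maximal dimension, and let $X_i'$ be the closures of its projections. Since $\dim E'>d$, the triple $(X'_0,X'_1,E')$ is an algebraic graph. Apply Theorem \ref{T: main} with $n=r+1$. We find that this graph is extremal, and that $d=\dim X_i'=n-1$.
\end{proof}

\subsection{Extending the Generic Isomorphism}

Let $\Gamma$ be uniform and extremal, so that the results of Section \ref{S: purity} apply. Write $D_i$ for the closure of $\eps(W^i_{n-2})$ in $X_i\times X_{i^*}$.

\begin{lemma}\label{L: separate}
Let $m,y,\dots,x$ be a path of length $n-1$, with $y\in X_i$. Then $y$ is the only neighbor $y'$ of $m$ with $(y',x)\in D_i$.
\end{lemma}
\begin{proof}
Let $W^\circ\subset W^{i+1}_{n-1}$ be the set of paths. By Fact \ref{F: AG}(2), $O=\eps(W^\circ)$ is open and $W^\circ\to O$ is finite. So the set $S$ of triples $(m,x,y)$ arising from paths $m,y,\dots,x$ is closed in $O\times X_i$.

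Let $T$ be the set of triples $(m,x,y')$ with $m\sim y'$ and $(y',x)\in D_i$. The map $T\to D_i$ is open, with irreducible generic fiber. So $T$ is irreducible, and its generic point arises from a generic walk. Hence $T\cap(O\times X_i)\subset S$. The lemma now follows from (G1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T: uniform}]
Put $Y_i=G/P_i$. By Theorem \ref{T: main} there is a generic isomorphism $(\varphi_0,\varphi_1)$ to the classical $n$-gon. After composing with a power of Frobenius, we may assume that each $\varphi_i$ is a rational map. Let $D_i'\subset Y_i\times Y_{i^*}$ be the irreducible divisor of non-opposite pairs. It contains no fiber of either projection. For each $\xi\in Y_{i^*}$, its fiber over $\xi$ is an ample divisor on $Y_i$, because $Y_i$ has Picard number one.

We first show that $\varphi_i$ is a morphism. Let $\widetilde X\subset X_i\times Y_i$ be the closure of its graph, and let $U\subset X_{i^*}$ be the domain of $\varphi_{i^*}$. The preimage of $D_i'$ in $\widetilde X\times U$ has pure codimension one, and it contains no fiber of either projection. So each of its components dominates both factors, and its generic point corresponds to a generic point of $D_i'$. Since generic walks correspond under $(\varphi_0,\varphi_1)$, this preimage projects into $D_i$.

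If $\varphi_i$ is undefined at $y'$, then by Zariski's main theorem the fiber of $\widetilde X$ over $y'$ contains a complete curve. This curve meets every ample divisor of $Y_i$. So $\{y'\}\times U\subset D_i$, and hence $\{y'\}\times X_{i^*}\subset D_i$. But we can choose a neighbor $m$ of $y'$, and a path $m,y,\dots,x$ of length $n-1$ with $y\neq y'$. This contradicts Lemma \ref{L: separate}.

So both $\varphi_i$ are morphisms. By continuity they preserve adjacency, and by the argument above the preimage of $D_i'$ is exactly $D_i$. Lemma \ref{L: separate} now shows that distinct neighbors of a vertex have distinct images. In particular, paths map to paths.

Suppose $\varphi_i(y)=\varphi_i(y')$. By Lemma \ref{L: connected}(1), a vertex $z\in X_{i+n-1}$ generic over $(y,y')$ is joined to both $y$ and $y'$ by paths of length $n-1$. The images of these paths coincide by (G1). Starting from $z$ and using injectivity on panels, we see that the paths themselves coincide. So $y=y'$. Finally, the images of the $\varphi_i$ are open by Fact \ref{F: AG}(2).
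\end{proof}

\subsection{Polygons}

\begin{proof}[Proof of Theorem \ref{T: polygons}]
(1) By elimination of imaginaries, we may assume that $X_0$, $X_1$ and $E$ are constructible. The panels of opposite vertices are in definable bijection, and any two vertices of $X_i$ have a common opposite. So all vertices of $X_i$ have panels of the same dimension $a_i\geq1$. Sorting the vertices by their distance from a fixed one gives $\dim X_{i+n-1}=a_i+\dots+a_{i+n-2}$. Hence $2\dim E=n(a_0+a_1)$.

Let $E'\subset E$ be irreducible, locally closed and of maximal dimension, and let $X'_i$ be the closures of its projections. We have $\dim X_i'\leq\dim E-a_i$, and the fibers of $E'\to X_i'$ have dimension at most $a_i$. So $\dim X_i'=\dim E-a_i$, and $(X_0',X_1',E')$ is extremal. By Theorem \ref{T: main}, $n\in\{3,4,6\}$, we have $a_0=a_1=1$, and this graph is generically classical.

It remains to show that $E$ has only one component of maximal dimension. Suppose a second one, $E''$, also dominates $X_i'$. From a generic $x\in X_i'$, take a generic walk of length $n-1$ in $E'$. Also take a generic walk consisting of two steps in $E''$ followed by $n-3$ steps in $E'$. By (G1), both walks end at points of $X'_{i+n-1}$ that are generic over $x$. After conjugating over $x$, we get two different paths of length $n-1$ with the same ends, a contradiction.

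So every neighbor of a generic $x\in X'_i$ that is not algebraic over $x$ is a generic $E'$-neighbor. Now let $z\in X_{i+n-1}$ have dimension $n-1$ over $x$. The path from $x$ to $z$ has length $n-1$, and each of its vertices has dimension $1$ over the previous ones. So the path stays in $E'$, and $z\in X'_{i+n-1}$. Thus each vertex set has just one component of maximal dimension, and then so does $E$.

(2) By the proof of (1), $\Gamma$ is uniform and extremal. By Theorem \ref{T: uniform}, we may regard it as a subgraph of the classical $n$-gon, with open vertex sets. Any two vertices of $\Gamma$ are joined in $\Gamma$ by a path of length at most $n$, and $n+2<2n$. So by (G1), $\Gamma$ contains every classical path of length $1$ or $2$ whose ends lie in $\Gamma$.

Hence $\Gamma$ is an induced subgraph, and a classical vertex outside $\Gamma$ has at most one neighbor in $\Gamma$. A generic walk from such a vertex therefore never enters $\Gamma$. But after $n-1$ steps it reaches a generic vertex, which does lie in $\Gamma$. So there is no vertex outside $\Gamma$.
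\end{proof}

\begin{remark}\label{R: KT}
The notion of algebraic polygon in \cite{KT} requires the geometric operations to be morphisms. Theorem \ref{T: polygons}(2) makes no such demand, and asks for smoothness and irreducibility instead. These do follow when the operations are morphisms on open domains. In that case the panels are homogeneous under projectivities, and coordinatization covers $X_0$, $X_1$ and $E$ by open products of punctured panels. So these varieties are smooth and equidimensional, and they are irreducible by Theorem \ref{T: polygons}(1).
\end{remark}

\subsection{Algebraically Defined Graphs}

\begin{proof}[Proof of Theorem \ref{T: ADG}]
The edge set of $\Gamma=\Gamma_K(f_2,\dots,f_r)$ is isomorphic to $\Aff^{r+1}$, and every panel is isomorphic to $\Aff^1$. So $\Gamma$ is uniform and extremal, with $n=r+1$. The first assertion follows from Theorems \ref{T: main} and \ref{T: uniform}.

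Now let $r=3$, in characteristic $0$. Then the $\varphi_i$ are open immersions. So $\Gamma$ is a subgraph of the symplectic quadrangle, with vertex sets $U_1\subset\PP^3$ and $U_0\subset Q$, both isomorphic to $\Aff^3$. Here $Q\subset\PP^4$ is the quadric of totally isotropic lines.

The variety $\Aff^3$ is affine, has trivial Picard group, and has only constant units. So the complement of each $U_i$ is an irreducible divisor that generates the Picard group. Thus $\PP^3\setminus U_1$ is a plane $\xi^\perp$, and $Q\setminus U_0$ is a hyperplane section. The complement of a smooth hyperplane section of $Q$ is isomorphic to $\mathrm{SL}_2$, which has Euler characteristic $0$. So our hyperplane is tangent to $Q$, say at $\eta$. In other words, $U_1$ and $U_0$ are the sets of vertices opposite to $\xi$ and to $\eta$.

An isotropic line through $\xi$ has no point in $U_1$, so it is not in $U_0$. Hence all these lines meet $\eta$, which forces $\xi\in\eta$. In the graph induced on $U_0\sqcup U_1$, every panel is then a copy of $\Aff^1$. An injective morphism $\Aff^1\to\Aff^1$ is onto, so $\Gamma$ equals this induced graph. Since $\mathrm{Sp}_4(K)$ is transitive on incident pairs $(\xi,\eta)$, the isomorphism type of $\Gamma$ does not depend on $f_2$ and $f_3$. In particular, $\Gamma\cong\Gamma_K(x_1y_1,x_1^2y_1)$.
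\end{proof}

\end{document}
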